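\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Open Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\cHyp}{\overline{\mathbb H}}
\newcommand{\mC}{{\mathcal C}}
\newcommand{\mA}{{\mathcal A}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Universal optimality and a minimum principle]
{Universal optimality of the $E_8$ and Leech lattices via a minimum principle}
\author{Claude}
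\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cohn, Kumar, Miller, Radchenko, and Viazovska showed that the $E_8$ and Leech
lattices have the least energy among all configurations of the same density,
whenever the potential is a completely monotonic function of squared
distance. We give a short proof of their theorem, including uniqueness among
periodic configurations. Every step can be checked by hand.

The proof needs no Fourier interpolation, optimal auxiliary functions, or
quasimodular forms. We express the Gaussian energy of a competing
configuration in terms of the modular function $\lambda$ and show that its
excess over the energy of the lattice obeys a minimum principle. This
principle follows from a single contour integral against a rational function.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Why should one arrangement of points be the best possible for many different
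force laws at once? The $E_8$ lattice in $\R^8$ and the Leech lattice in
$\R^{24}$ have this property, by a theorem of Cohn, Kumar, Miller, Radchenko,
and Viazovska \cite{CKMRV22}. Their paper is a hundred pages long, and its
decisive inequalities are verified by computer. Here we derive the theorem
from Cauchy's theorem and the classical identities for Jacobi's theta
functions.

\subsection{Energy and universal optimality}

We use the definitions from \cite{CKMRV22}. A \emph{configuration} is a
nonempty set $\mC \subseteq \R^d$ that has finitely many points in each ball.
Let $B_r$ be the closed ball of radius $r$ about the origin, and let
$\mC_r = \mC \cap B_r$. The \emph{density} of $\mC$ is
$\lim_{r\to\infty} |\mC_r|/\vol(B_r)$, when this limit exists. A
configuration is \emph{periodic} if it is a finite union of translates of a
lattice.

For a potential function $p \colon (0,\infty) \to [0,\infty)$, the
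\emph{lower $p$-energy} of $\mC$ is
\[
E_p(\mC) = \liminf_{r\to\infty} \frac{1}{|\mC_r|}
\sum_{\substack{x,y \in \mC_r\\ x \ne y}} p\big(|x-y|\big) \in [0,\infty].
\]
It is called the \emph{$p$-energy} if the limit inferior is a limit. We say
$p$ is a \emph{completely monotonic function of squared distance} if
$p(r) = \psi(r^2)$, where $\psi$ is smooth and $(-1)^j \psi^{(j)} \ge 0$ for
all $j \ge 0$. Examples include the inverse power laws and the Gaussians
\[
p_t(r) = e^{-\pi t r^2}.
\]

\begin{definition}
A configuration $\mC$ of positive density is \emph{universally optimal} if,
for each completely monotonic function of squared distance $p$, its
$p$-energy exists and $E_p(\mC') \ge E_p(\mC)$ for all configurations $\mC'$
of the same density.
\end{definition}

Let $\Lambda_8$ be the $E_8$ lattice and $\Lambda_{24}$ the Leech lattice. Up
to isometry, $\Lambda_8$ is the only even unimodular lattice in $\R^8$, and
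$\Lambda_{24}$ is the only one in $\R^{24}$ with no vectors of squared length
$2$ (see \cite[Proposition~2.5 and Theorem~4.1]{Eb}). We will need nothing
else about them. Our goal is the following theorem, which was conjectured in
\cite{CK} and proved in \cite{CKMRV22}.

\begin{theorem} \label{theorem:main}
Let $d$ be $8$ or $24$. Then $\Lambda_d$ is universally optimal. Moreover,
suppose $\mC$ is a periodic configuration of density $1$ in $\R^d$ and
$E_p(\mC) = E_p(\Lambda_d) < \infty$ for some completely monotonic function
of squared distance $p$ that is not identically zero. Then $\mC$ is isometric
to $\Lambda_d$.
\end{theorem}

\subsection{Linear programming bounds and their duals}

The proof in \cite{CKMRV22} is based on linear programming bounds. Cohn and
Elkies \cite{CE} developed these bounds for sphere packing, and they were
extended to energy by Cohn and Kumar \cite{CK} and to non-periodic
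configurations by Cohn and de~Courcy-Ireland \cite{CdCI}. A sharp bound
requires an auxiliary function that lies below the potential, has nonnegative
Fourier transform, and attains equality in both conditions at every nonzero
lattice vector. Viazovska \cite{V} found the corresponding function for
sphere packing in $\R^8$, and her method was carried over to $\R^{24}$ in
\cite{CKMRV17}. For energy, the auxiliary functions in \cite{CKMRV22} come
from a Fourier interpolation formula. Their signs are controlled by
quasimodular kernels in two variables, whose positivity is proved using
interval arithmetic.

The one-variable inequalities needed for sphere packing have since been
proved without numerical computation, by Romik \cite{Ro} in dimension $8$ and
by Lee \cite{Lee24} in both dimensions. Lee \cite{Lee26} has also given a new
proof of one of the one-variable inequalities in \cite{CKMRV22}. We know of
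no such treatment of the two-variable inequalities, and of no other proof of
Theorem~\ref{theorem:main}.

We will work on the dual side of the linear program, where the unknowns are
measures (compare \cite{CT}). All measures in this paper are nonnegative
Borel measures. For a measure $\mu$ on $[0,\infty)$ and $\tau$ in the upper
half-plane $\Hyp$, set
\[
\Theta_\mu(\tau) = 1 + \int e^{\pi i s \tau} \, d\mu(s).
\]

\begin{definition}
A pair $(\mu,\nu)$ of measures on $[0,\infty)$ is \emph{admissible} in
dimension $d$ if the integrals defining $\Theta_\mu$ and $\Theta_\nu$
converge absolutely on $\Hyp$ and
\begin{equation} \label{eq:admissible}
\Theta_\mu(i/t) = t^{d/2}\, \Theta_\nu(it) \qquad \text{for all $t>0$.}
\end{equation}
\end{definition}

This condition is symmetric in $\mu$ and $\nu$. One should think of $\mu$ as
the distribution of squared distances in a configuration of density $1$, so
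that $\Theta_\mu(it)-1$ is its $p_t$-energy, and of $\nu$ as its diffraction
pattern. For example, Poisson summation shows that
$\mu=\nu=\sum_{v \in \Lambda_d\setminus\{0\}} \delta_{|v|^2}$ is an
admissible pair, for which $\Theta_\mu$ is the theta series
$\Theta_{\Lambda_d}(\tau) = \sum_{v \in \Lambda_d} e^{\pi i |v|^2\tau}$.
Theorem~\ref{theorem:main} will follow from the next statement.

\begin{theorem} \label{theorem:theta}
Let $d$ be $8$ or $24$, and let $(\mu,\nu)$ be admissible in dimension $d$.
Then either $\Theta_\mu(it) > \Theta_{\Lambda_d}(it)$ for all $t>0$, or
$\Theta_\mu = \Theta_{\Lambda_d}$ identically.
\end{theorem}

\subsection{Proof techniques}

The positivity of $\mu$ implies that
\begin{equation} \label{eq:basic}
\Theta_\mu(it) - \Re \Theta_\mu(1+it)
= \int (1-\cos \pi s)\, e^{-\pi s t} \, d\mu(s) \ge 0,
\end{equation}
and equality holds for an even lattice. This inequality compares the values
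of $\Theta_\mu$ on two sides of the ideal triangle with vertices $0$, $1$,
and $\infty$. The same inequality for $\nu$ controls the third side. The
modular function $\lambda$ maps this triangle onto a half-plane, and turns a
suitably normalized version of $\Theta_\mu - \Theta_{\Lambda_d}$ into a
holomorphic function whose real part outside $[0,1]$ is bounded above in
terms of its values on $[0,1]$.

Suppose this function is not positive on $(0,1)$. After adding a simple
comparison function, we obtain a function $F$ that is nonnegative on $[0,1]$
and has a double root at an interior point $a$. We then integrate
\[
\frac{F(z)}{z(1-z)(z-a)^2}
\]
along the real line. The real part of the integral is zero by Cauchy's
theorem, but the contribution from $(0,1)$ strictly outweighs the rest unless
$F=0$. In dimension $8$ that is the whole argument. In dimension $24$ we must
first subtract explicit elementary functions to account for distances of at
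most $\sqrt{2}$.

\subsection{Origins of the argument}

Several of the ingredients have appeared before. The factor
$1-\cos\pi s = 2\sin^2(\pi s/2)$ in \eqref{eq:basic} is the one that produces
the double roots of Viazovska's function \cite{V}. The coordinate $\lambda$
is used for the computer verification in \cite{CKMRV22}, where distances of
at most $\sqrt2$ in $\R^{24}$ also need separate treatment. Hartman,
Maz\'a\v{c}, and Rastelli \cite{HMR} used $\lambda$ to identify the sphere
packing auxiliary functions with analytic functionals from the conformal
bootstrap \cite{MP}, and in that subject the left side of \eqref{eq:basic} is
known as a double discontinuity \cite{CH}.

The closest precedent for our approach is the work of Paulos \cite{Pa}. He
recovers a conformal correlator from its double discontinuity by an integral
formula, and deduces pointwise bounds from the positivity of the kernel,
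which he observes in the cases he computes. The new elements here are the
minimum principle, which makes it unnecessary to construct such a kernel or
determine its sign, and the correction terms in dimension $24$. The idea of
integrating against $(z-a)^{-2}$ at a minimum point is borrowed from the
usual proof of the strong maximum principle for the half-Laplacian.

\subsection{Organization of the paper}

Section~\ref{sec:background} recalls the classical facts we use and makes the
change of variables. We prove the minimum principle in
Section~\ref{sec:minimum} and Theorem~\ref{theorem:theta} in
Section~\ref{sec:theta}. Section~\ref{sec:energy} deduces
Theorem~\ref{theorem:main} by standard arguments, and
Section~\ref{sec:open} discusses what the method leaves open.

\section{Preliminaries on theta functions} \label{sec:background}

\subsection{Jacobi's theta functions and the modular function $\lambda$}

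For $\tau \in \Hyp$ and $s \in \R$, we write $q = e^{\pi i \tau}$ and
$q^s = e^{\pi i s \tau}$. Let
\[
U = \Big(\sum_{j\in\Z} q^{j^2}\Big)^4, \qquad
V = \Big(\sum_{j\in\Z} q^{(j+1/2)^2}\Big)^4, \qquad
W = \Big(\sum_{j\in\Z} (-1)^j q^{j^2}\Big)^4.
\]
We need the identity $U=V+W$, the transformation laws
\begin{equation} \label{eq:laws}
\begin{aligned}
(U,V,W)(\tau+1) &= (W,-V,U)(\tau),\\
(U,V,W)(-1/\tau) &= -\tau^2\, (U,W,V)(\tau),
\end{aligned}
\end{equation}
and the product formulas
\[
V = 16q \prod_{j\ge1} (1-q^{2j})^4(1+q^{2j})^8, \qquad
UVW = 16q \prod_{j\ge1} (1-q^{2j})^{12}
\]
(see \cite[Chapter~XXI]{WW}). In particular, $U$, $V$, and $W$ have no roots
in $\Hyp$. Set $\lambda = V/U$ and $\Delta = (UVW/16)^2$. Then
$1-\lambda = W/U$, and therefore
\begin{align}
\Delta &= \frac{U^6\lambda^2(1-\lambda)^2}{256}
= q^2\prod_{j\ge1}(1-q^{2j})^{24}, \label{eq:Delta}\\
\frac{\lambda^2}{256(1-\lambda)} &= \frac{V^3}{256\,UVW}
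= q^2\prod_{j\ge1}(1+q^{2j})^{24}. \label{eq:lambdaprod}
\end{align}
By \eqref{eq:laws},
\[
\lambda(\tau+1) = \frac{\lambda(\tau)}{\lambda(\tau)-1}
\qquad\text{and}\qquad
\lambda(-1/\tau) = 1-\lambda(\tau).
\]

Let $\cHyp = \Hyp \cup \R$, and consider the ideal triangle
\[
\mT = \{\tau \in \Hyp : 0 \le \Re \tau \le 1,\ |\tau-1/2| \ge 1/2\}.
\]
The function $\lambda$ maps $\mT$ homeomorphically onto
$\cHyp\setminus\{0,1\}$, and its interior conformally onto $\Hyp$. The
vertices $\infty$, $0$, $1$ correspond to $0$, $1$, $\infty$, respectively,
and the positive imaginary axis corresponds to $(0,1)$ (see
\cite[Chapter~7, Section~3.5]{Ah}).

\subsection{Passing to the $\lambda$-plane} \label{subsec:passing}

Let $\mA$ be the real vector space of continuous functions
$f\colon \cHyp\setminus\{0,1\} \to \C$ that are holomorphic on $\Hyp$ and
real on $(0,1)$. By Schwarz reflection, such a function extends
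holomorphically across $(0,1)$ and is determined by its values there. Limits
and asymptotics in $z$ are always taken within $\cHyp$.

For $f \in \mA$, define $f^* \in \mA$ by $f^*(z) = \overline{f(1-\bar z)}$.
For $k \in \{0,2\}$ and $0<x<1$, define
\[
D_kf(x) = f(x) - (1-x)^k \Re f\Big(\frac{x}{x-1}\Big).
\]
Note that
\begin{equation} \label{eq:Dstar}
D_kf^*(1-x) = f(x) - x^k \Re f(1/x).
\end{equation}

Now let $(d,k,M)$ be $(8,2,U^2)$ or $(24,0,\Delta)$. In both cases $M$ is
positive on the imaginary axis and satisfies
\[
M(-1/\tau) = \tau^{d/2}M(\tau) \qquad\text{and}\qquad
M(\tau+1) = \big(1-\lambda(\tau)\big)^k M(\tau).
\]
For $s \ge 0$, define $e_s \in \mA$ by $e_s(\lambda(\tau)) = q^s/M(\tau)$ for
$\tau \in \mT$. This function is positive on $(0,1)$. If $x = \lambda(it)$,
then $x/(x-1) = \lambda(1+it)$, and so
\begin{equation} \label{eq:De}
D_k e_s = (1-\cos\pi s)\, e_s \qquad\text{on $(0,1)$.}
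\end{equation}
Given an admissible pair $(\mu,\nu)$, define $g_\mu \in \mA$ by
\[
g_\mu(\lambda(\tau)) = \frac{\Theta_\mu(\tau)-\Theta_{\Lambda_d}(\tau)}{M(\tau)}
\qquad\text{for $\tau \in \mT$,}
\]
and define $g_\nu$ in the same way. Equivalently,
\begin{equation} \label{eq:gsum}
g_\mu = \int e_s \, d\mu(s) - \sum_{v \in \Lambda_d\setminus\{0\}} e_{|v|^2}.
\end{equation}
Theorem~\ref{theorem:theta} says that $g_\mu$ is either positive on $(0,1)$
or identically zero.

\begin{lemma} \label{lemma:g}
For every admissible pair, $g_\mu^* = g_\nu$, and $g_\mu(z) = O(|z|^2)$ as
$z \to \infty$.
\end{lemma}

\begin{proof}
By analytic continuation, \eqref{eq:admissible} gives
$\Theta_\mu(-1/\tau) = \tau^{d/2}\Theta_\nu(\tau)$, and likewise
$\Theta_{\Lambda_d}(-1/\tau) = \tau^{d/2}\Theta_{\Lambda_d}(\tau)$. Replacing
$\tau$ with $-\bar\tau$ conjugates each of $\Theta_\mu$,
$\Theta_{\Lambda_d}$, $M$, and $\lambda$. The reflection
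$\tau \mapsto 1/\bar\tau$ preserves $\mT$, and
$\lambda(1/\bar\tau) = 1-\overline{\lambda(\tau)}$. Thus
\[
g_\mu^*(\lambda(\tau)) = \overline{g_\mu(\lambda(1/\bar\tau))}
= \frac{\Theta_\mu(-1/\tau)-\Theta_{\Lambda_d}(-1/\tau)}{M(-1/\tau)}
= g_\nu(\lambda(\tau)).
\]

For the growth bound, let $\tau \to 1$ in $\mT$. Then $\tau = 1-1/w$, where
$0 \le \Re w \le 1$ and $\Im w \to \infty$. The number
$y = \Im\tau = (\Im w)/|w|^2$ is asymptotic to $1/|w|$, and once $y \le 1$,
\[
|\Theta_\mu(\tau)| \le \Theta_\mu(iy) = y^{-d/2}\,\Theta_\nu(i/y)
\le y^{-d/2}\,\Theta_\nu(i) = O\big(|w|^{d/2}\big).
\]
The same bound holds for $\Theta_{\Lambda_d}$. On the other hand,
$V(\tau) = w^2W(w) \sim w^2$ by \eqref{eq:laws}. It follows that
\[
\frac{\Theta_\mu-\Theta_{\Lambda_d}}{U^{d/4}}
= O\big(|V/U|^{d/4}\big) = O\big(|\lambda|^{d/4}\big).
\]
For $d=8$ this is the claim. For $d=24$ we divide by
$\Delta/U^6 = \lambda^2(1-\lambda)^2/256$.
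\end{proof}

\section{A minimum principle} \label{sec:minimum}

The following proposition is the core of the proof. It makes no reference to
modular forms.

\begin{proposition} \label{prop:minimum}
Let $k \in \{0,2\}$, and suppose $f \in \mA$ has the following properties:
\begin{enumerate}
\item $f(z) = O(|z|^{5/2})$ as $z \to \infty$,
\item $f(z)$ and $f^*(z)$ have finite, nonnegative limits as $z \to 0$, and
\item $D_kf \ge 0$ and $D_kf^* \ge 0$ on $(0,1)$.
\end{enumerate}
Then either $f>0$ on $(0,1)$, or $f$ is identically zero.
\end{proposition}

\begin{proof}
By (2), $f$ extends continuously to $\cHyp$, with $f(0) \ge 0$ and
$f(1) \ge 0$. Assume that $f \le 0$ at some point of $(0,1)$. We must show
that $f=0$.

The polynomial $b(z) = (1-z+z^2)^{k/2}$ is positive on $[0,1]$ and satisfies
$b^*=b$ and $D_kb=0$. Let $c$ be the minimum of $f/b$ on $[0,1]$. Then
$c \le 0$, and because $f$ is nonnegative at the endpoints, the minimum is
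attained at some $a \in (0,1)$. The function $F = f-cb$ is nonnegative on
$[0,1]$, vanishes at $a$, and again satisfies (1) and (3). Since $k \le 2$
and $F(x) \ge 0$, property (3) and \eqref{eq:Dstar} imply that
\begin{equation} \label{eq:twobounds}
(1-x)^2 \Re F\Big(\frac{x}{x-1}\Big) \le F(x)
\qquad\text{and}\qquad
x^2 \Re F(1/x) \le F(x)
\end{equation}
for $0<x<1$.

Because $F$ is holomorphic near $a$ and has a minimum on $[0,1]$ there, it
vanishes to order at least two at $a$. Therefore
\[
\Phi(z) = \frac{F(z)}{z(1-z)(z-a)^2}
\]
is continuous on $\cHyp\setminus\{0,1\}$ and holomorphic on $\Hyp$. For small
$\e>0$, set $\e' = \e/(1-\e)$. The maps $x \mapsto x/(x-1)$, $x \mapsto x$,
and $x \mapsto 1/x$ take $[\e,1-\e]$ to the intervals
\[
[1-1/\e,\,-\e'], \qquad [\e,\,1-\e], \qquad\text{and}\qquad [1+\e',\,1/\e].
\]
Join these intervals by three semicircles in $\cHyp$ to form a closed
contour. By Cauchy's theorem, the integral of $\Phi$ around it is zero. As
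$\e \to 0$, the integral over the large semicircle tends to $0$ by (1), while
the integrals over the small ones tend to $-\pi i F(0)/a^2$ and
$\pi i F(1)/(1-a)^2$. These limits have real part zero, and so
\begin{equation} \label{eq:cauchy}
\lim_{\e\to0} \int_\e^{1-\e}
\Re\bigg(\Phi(x) + \frac{1}{(1-x)^2}\,\Phi\Big(\frac{x}{x-1}\Big)
+ \frac{1}{x^2}\,\Phi\Big(\frac1x\Big)\bigg)\,dx = 0.
\end{equation}

For $x \ne a$, the integrand in \eqref{eq:cauchy} equals
\[
\frac{F(x)}{x(1-x)(x-a)^2}
- \frac{(1-x)^2\Re F\big(x/(x-1)\big)}{x\,(x+a-ax)^2}
- \frac{x^2\Re F(1/x)}{(1-x)(1-ax)^2}.
\]
By \eqref{eq:twobounds} and the identity
$\frac{1}{x(1-x)} = \frac1x+\frac{1}{1-x}$, it is at least
\[
\frac{F(x)}{x}\bigg(\frac{1}{(x-a)^2}-\frac{1}{(x+a-ax)^2}\bigg)
+ \frac{F(x)}{1-x}\bigg(\frac{1}{(x-a)^2}-\frac{1}{(1-ax)^2}\bigg).
\]
Both expressions in large parentheses are strictly positive, because
\[
|x-a| < \max(x,a) < x+a-ax
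\qquad\text{and}\qquad
|x-a| < 1-\min(x,a) < 1-ax.
\]
Since $F$ is continuous and nonnegative on $[0,1]$, equation
\eqref{eq:cauchy} forces it to vanish there, and hence $f=cb$. Finally,
$c = f(0) \ge 0$, so $c=0$ and $f=0$.
\end{proof}

\section{Proof of the theta function inequality} \label{sec:theta}

In this section we prove Theorem~\ref{theorem:theta}, using the notation of
Section~\ref{subsec:passing}.

\subsection{Eight dimensions}

Let $d=8$. We apply Proposition~\ref{prop:minimum} to $f=g_\mu$ with $k=2$.
By Lemma~\ref{lemma:g}, hypothesis (1) holds and $f^* = g_\nu$. As
$\Im\tau \to \infty$, we have $U \to 1$, $\Theta_{\Lambda_8} \to 1$, and
$\Theta_\mu \to 1+\mu(\{0\})$ by dominated convergence. Thus
$g_\mu(z) \to \mu(\{0\}) \ge 0$ as $z \to 0$. Because $\Lambda_8$ is even,
\eqref{eq:De} and \eqref{eq:gsum} show that
\[
D_2 g_\mu = \int (1-\cos\pi s)\,e_s\,d\mu(s) \ge 0.
\]
The same reasoning applies to $g_\nu$, so (2) and (3) hold as well. This
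proves Theorem~\ref{theorem:theta} for $d=8$.

\subsection{Correction terms for short distances}

For the rest of this section, let $d=24$. Now $e_s = q^s/\Delta$ is unbounded
near $z=0$ when $s<2$, so hypothesis (2) can fail for $g_\mu$. We will remove
the singularity by subtracting a positive function $h_s$ from $e_s$, in a way
that preserves the other two hypotheses.

For $0 \le s \le 2$, let $n=n(s)$ be an integer nearest to $2-s$, namely
\[
n = \begin{cases}
2 & \text{if $0 \le s < 1/2$,}\\
1 & \text{if $1/2 \le s < 3/2$, and}\\
0 & \text{if $3/2 \le s \le 2$.}
\end{cases}
\]
In each case,
\begin{equation} \label{eq:n}
|s+n-2| \le 1/2 \qquad\text{and}\qquad 2s+n \ge 2.
\end{equation}
Let $P_s$ be the Taylor polynomial of degree $n$ of
\[
(1-z)^{-1-s/2} = 1 + \Big(1+\frac s2\Big)z
+ \Big(1+\frac s2\Big)\Big(1+\frac s4\Big)z^2 + \cdots,
\]
and define $h_s \in \mA$ by
\[
h_s(z) = (z/16)^{s-2}\,(1-z)^2\,P_s(z).
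\]
Here and below, powers of $z$ and $1-z$ denote the branches that are
continuous on $\cHyp\setminus\{0,1\}$ and positive on $(0,1)$.

\begin{lemma} \label{lemma:h}
For $0 \le s \le 2$, the function $h_s$ is positive on $(0,1)$ and has the
following properties, with implied constants independent of $s$:
\begin{enumerate}
\item $h_s(z) = O(|z|^{5/2})$ as $z \to \infty$, and $h_s^*(z) = O(|z|^2)$ as
$z \to 0$,
\item $e_s(z)-h_s(z) = (48-12s)\,q^s + O(|z|^{1/2})$ as
$z=\lambda(\tau) \to 0$ with $\tau \in \mT$,
\item $D_0(e_s-h_s) \ge 0$ on $(0,1)$, and
\item $D_0h_s^* \le 0$ on $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity and part (1) follow from the definition and $s+n \le 5/2$.

For parts (2) and (3), we compare both $e_s$ and $h_s$ with
\[
u_s(z) = (z/16)^{s-2}(1-z)^{1-s/2}.
\]
By \eqref{eq:Delta} and \eqref{eq:lambdaprod}, for $z = \lambda(\tau)$ we
have
\begin{equation} \label{eq:products}
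e_s(z) = q^{s-2}\prod_{j\ge1}(1-q^{2j})^{-24}, \qquad
u_s(z) = q^{s-2}\prod_{j\ge1}(1+q^{2j})^{-12(2-s)},
\end{equation}
first on the imaginary axis and then on $\mT$ by analytic continuation.
Furthermore,
\begin{equation} \label{eq:remainder}
u_s(z)-h_s(z) = (z/16)^{s-2}(1-z)^2R_s(z),
\end{equation}
where $R_s(z) = (1-z)^{-1-s/2}-P_s(z)$. As $z \to 0$ we have $z \sim 16q$,
and these formulas give
\[
e_s-u_s = q^s\big(48-12s+O(|q|^2)\big)
\qquad\text{and}\qquad
u_s-h_s = O\big(|z|^{s+n-1}\big).
\]
Part (2) follows, since $s+n-1 \ge 1/2$.

When $0<q<1$, the products \eqref{eq:products} show that
$e_s \ge q^{s-2} \ge u_s$. They also show that replacing $\tau=it$ with
$1+it$ multiplies both $e_s$ and $u_s$ by $e^{\pi i s}$. Therefore
\[
D_0(e_s-u_s) = (1-\cos\pi s)(e_s-u_s) \ge 0.
\]
Next, every derivative of $y \mapsto (1-y)^{-1-s/2}$ is positive on
$(-\infty,1)$, so by Taylor's theorem $R_s(y)$ has the same sign as
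$y^{n+1}$ there. By \eqref{eq:remainder}, $u_s-h_s \ge 0$ on $(0,1)$. On
$(-\infty,0)$, the real part of $u_s-h_s$ is a positive multiple of
\[
(-1)^{n+1}\cos\big(\pi(s-2)\big) = -\cos\big(\pi(s+n-2)\big),
\]
which is at most $0$ by \eqref{eq:n}. Thus $D_0(u_s-h_s) \ge 0$, and adding
the two inequalities proves part (3).

By \eqref{eq:Dstar}, part (4) asserts that $h_s(x) \le h_s(1/x)$ for $0<x<1$.
Let $c \ge 1$ be the leading coefficient of $P_s$. Because $n \le 2$ and
$P_s(0)=1$,
\[
x^nP_s(1/x)-P_s(x) = (c-1)(1-x^n) \ge 0.
\]
Using \eqref{eq:n} once more, we conclude that
\[
\frac{h_s(1/x)}{h_s(x)} = x^{2-2s}\,\frac{P_s(1/x)}{P_s(x)}
\ge x^{2-2s-n} \ge 1. \qedhere
\]
\end{proof}

\subsection{Twenty-four dimensions}

Let $(\mu,\nu)$ be admissible. Both measures are finite on $[0,2]$, and
$h_s(z)$ is piecewise continuous in $s$ and locally bounded in $z$, uniformly
in $s$. We can therefore define elements of $\mA$ by
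\[
H_\mu = \int_{[0,2]} h_s\,d\mu(s), \qquad
H_\nu = \int_{[0,2]} h_s\,d\nu(s), \qquad
f = g_\mu - H_\mu - H_\nu^*.
\]
We will apply Proposition~\ref{prop:minimum} to $f$ with $k=0$. Hypothesis
(1) follows from Lemma~\ref{lemma:g} and Lemma~\ref{lemma:h}(1). Since
$f^* = g_\nu-H_\nu-H_\mu^*$ is obtained from $f$ by exchanging $\mu$ and
$\nu$, it is enough to check the parts of (2) and (3) that concern $f$.

By \eqref{eq:gsum},
\begin{equation} \label{eq:fourterms}
f = \int_{[0,2]} (e_s-h_s)\,d\mu(s) + \int_{(2,\infty)} e_s\,d\mu(s)
- \sum_{v\in\Lambda_{24}\setminus\{0\}} e_{|v|^2}
- \int_{[0,2]} h_s^*\,d\nu(s).
\end{equation}
Let $z \to 0$. The first term tends to $48\,\mu(\{0\})$ by
Lemma~\ref{lemma:h}(2), and the last tends to $0$ by Lemma~\ref{lemma:h}(1).
The two middle terms involve only exponents $s>2$, because the Leech lattice
has no vectors of squared length $2$. They tend to $0$ by dominated
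convergence, since $|e_s| \le 2|q|^{s-2} \le 2e^{-\pi(s-2)}$ for all $s>2$
once $\Im\tau$ is large. Thus $f(z) \to 48\,\mu(\{0\}) \ge 0$, which gives
(2).

Now apply $D_0$ to \eqref{eq:fourterms}. The first term contributes a
nonnegative amount by Lemma~\ref{lemma:h}(3), and so does the second by
\eqref{eq:De}. The third contributes zero because $\Lambda_{24}$ is even. The
last, including its sign, contributes a nonnegative amount by
Lemma~\ref{lemma:h}(4). This gives (3).

Hence $f$ is either positive on $(0,1)$ or identically zero. The same is true
of $H_\mu$ and $H_\nu^*$, because each $h_s$ is positive on $(0,1)$. It is
therefore true of their sum $g_\mu = f+H_\mu+H_\nu^*$, which completes the
proof of Theorem~\ref{theorem:theta}.

\section{From theta functions to universal optimality} \label{sec:energy}

\subsection{Admissible pairs from configurations}

We begin with a periodic configuration $\mC$ of density $1$. Write it as a
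disjoint union of translates $\Gamma+v_1,\dots,\Gamma+v_N$ of a lattice
$\Gamma$ of covolume $N$, and let $\Gamma^*$ be the dual lattice. Poisson
summation over $\Gamma$ shows that the measures
\[
\mu_\mC = \frac1N \sum_{j=1}^N \sum_{x \in \mC\setminus\{v_j\}} \delta_{|x-v_j|^2},
\qquad
\nu_\mC = \sum_{\xi \in \Gamma^*\setminus\{0\}}
\bigg|\frac1N\sum_{j=1}^N e^{2\pi i\langle v_j,\xi\rangle}\bigg|^2\delta_{|\xi|^2}
\]
form an admissible pair. For every $p \ge 0$, the $p$-energy of $\mC$ exists
and is given by
\begin{equation} \label{eq:periodic}
E_p(\mC) = \int p\big(\sqrt{s}\big)\,d\mu_\mC(s).
\end{equation}
Indeed, fix $j$ and $x \in \mC\setminus\{v_j\}$. The proportion of points
$y \in \mC_r$ such that $y \in \Gamma+v_j$ and $y+x-v_j \in \mC_r$ is at most
$1$ and tends to $1/N$. Equation~\eqref{eq:periodic} follows by dominated
convergence if its right side is finite, and by Fatou's lemma if not.

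For arbitrary configurations we pass to a limit, as in the construction of
autocorrelation measures in diffraction theory \cite{Hof}. (See \cite{CCV}
for the analogous formalism for point processes.)

\begin{lemma} \label{lemma:limit}
Let $\mC$ be a configuration of density $1$ in $\R^d$, and let $t_0>0$. If
$E_{p_{t_0}}(\mC)<\infty$, then there is an admissible pair $(\mu,\nu)$ in
dimension $d$ such that $\Theta_\mu(it_0) = 1+E_{p_{t_0}}(\mC)$.
\end{lemma}

\begin{proof}
For $t>0$ and large $r$, let
\[
\theta_r(t) = \frac{1}{|\mC_r|}\sum_{x,y\in\mC_r} e^{-\pi t|x-y|^2}.
\]
The formula for the Fourier transform of a Gaussian gives
\[
t^{-d/2}\theta_r(1/t) = \frac{1}{|\mC_r|}\int_{\R^d} e^{-\pi t|\xi|^2}
\bigg|\sum_{x\in\mC_r} e^{2\pi i\langle x,\xi\rangle}\bigg|^2\,d\xi.
\]
Thus there are measures $\alpha_r$ and $\beta_r$ on $[0,\infty)$ such that
\begin{equation} \label{eq:laplace}
\theta_r(t) = \int e^{-\pi st}\,d\alpha_r(s)
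\qquad\text{and}\qquad
t^{-d/2}\theta_r(1/t) = \int e^{-\pi st}\,d\beta_r(s).
\end{equation}
In particular, $\theta_r(t)$ is nonincreasing in $t$ and $t^{d/2}\theta_r(t)$
is nondecreasing, so that
$\theta_r(t) \le \max\big(1,(t_0/t)^{d/2}\big)\,\theta_r(t_0)$.

Let $r \to \infty$ along a sequence for which
$\theta_r(t_0) \to 1+E_{p_{t_0}}(\mC)$. Both integrals in \eqref{eq:laplace}
then remain bounded for each $t>0$. After passing to a subsequence, we may
assume that $\alpha_r$ and $\beta_r$ converge vaguely to measures $\alpha$
and $\beta$ on $[0,\infty)$. The integrals converge too, because the bound at
$t/2$ shows that the range $s>S$ contributes $O(e^{-\pi St/2})$ uniformly in
$r$. Hence $\theta_r$ converges pointwise to a function $\theta$, and
\eqref{eq:laplace} holds for $\theta$, $\alpha$, and $\beta$. We can take
$\mu=\alpha-\delta_0$ and $\nu=\beta-\delta_0$, provided that
\[
\alpha(\{0\}) = \lim_{t\to\infty}\theta(t)
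\qquad\text{and}\qquad
\beta(\{0\}) = \lim_{t\to0} t^{d/2}\theta(t)
\]
are both at least $1$.

The terms with $x=y$ show that $\theta(t) \ge 1$. For the second limit, let
$\varphi(x) = (2t)^{d/2}e^{-2\pi t|x|^2}$, so that $\int\varphi=1$ and
$(\varphi*\varphi)(x) = t^{d/2}e^{-\pi t|x|^2}$. For each $\ell>0$, the
Cauchy--Schwarz inequality on $B_{r+\ell}$ yields
\[
t^{d/2}\theta_r(t)
= \frac{1}{|\mC_r|}\int_{\R^d}\Big(\sum_{x\in\mC_r}\varphi(w-x)\Big)^2\,dw
\ge \frac{|\mC_r|}{\vol(B_{r+\ell})}\bigg(\int_{B_\ell}\varphi\bigg)^2.
\]
Since $\mC$ has density $1$, letting $r\to\infty$ and then $\ell\to\infty$
gives $t^{d/2}\theta(t) \ge 1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}

Let $\mC$ be any configuration of density $1$ in $\R^d$, where $d$ is $8$ or
$24$. Lemma~\ref{lemma:limit} and Theorem~\ref{theorem:theta} show that
\begin{equation} \label{eq:gaussian}
E_{p_t}(\mC) \ge \Theta_{\Lambda_d}(it)-1 = E_{p_t}(\Lambda_d)
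\end{equation}
for all $t>0$ (there is nothing to prove if the left side is infinite). For
the constant function $p_0=1$, both energies are infinite.

Let $p$ be a completely monotonic function of squared distance. The
$p$-energy of $\Lambda_d$ exists by \eqref{eq:periodic}. Bernstein's theorem
\cite[Chapter~IV, Section~12]{Wi} provides a measure $\omega$ on $[0,\infty)$
such that $p(r) = \int p_t(r)\,d\omega(t)$ for all $r>0$. We apply Fatou's
lemma along a sequence of radii that attains the limit inferior in
$E_p(\mC)$, and then use \eqref{eq:gaussian} and Tonelli's theorem, to obtain
\[
E_p(\mC) \ge \int E_{p_t}(\Lambda_d)\,d\omega(t) = E_p(\Lambda_d).
\]
Thus $\Lambda_d$ is universally optimal.

Now suppose that $\mC$ is periodic, $p \ne 0$, and
$E_p(\mC) = E_p(\Lambda_d) < \infty$. Then $\omega \ne 0$ and
$\omega(\{0\})=0$, and \eqref{eq:periodic} implies that
\[
\int_{(0,\infty)} \big(\Theta_{\mu_\mC}(it)-\Theta_{\Lambda_d}(it)\big)\,d\omega(t) = 0.
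\]
By Theorem~\ref{theorem:theta}, $\Theta_{\mu_\mC} = \Theta_{\Lambda_d}$. A
measure is determined by its Laplace transform, so the distances that occur
in $\mC$ are exactly those that occur in $\Lambda_d$.

We finish as in \cite[Section~8]{CE} and \cite[Section~6.1]{CKMRV22}.
Translate $\mC$ so that it contains $0$. All squared distances in $\mC$ are
even integers, so all inner products between its points are integers. Since
$\mC$ spans $\R^d$, the group $L$ it generates is an even lattice. The
squared covolume of $L$ is a positive integer, and $L$ contains a set of
density $1$, so $L$ is unimodular. The set $L\setminus\mC$ then has density
zero and is invariant under the period lattice $\Gamma$, so it is empty. Thus
$\mC$ is an even unimodular lattice, with no vectors of squared length $2$ if
$d=24$, and it is therefore isometric to $\Lambda_d$. \qed

\section{Consequences and open questions} \label{sec:open}

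Theorem~\ref{theorem:theta} also gives a short route to the sphere packing
theorems of \cite{V} and \cite{CKMRV17}. If a periodic configuration $\mC$ of
density $1$ has minimal distance $r_0$, then
$\Theta_{\mu_\mC}(it)-1 = O\big(e^{-\pi r_0^2t}\big)$ as $t \to \infty$. Hence
$r_0$ cannot exceed the minimal distance of $\Lambda_d$, and this suffices
because periodic packings come arbitrarily close to the optimal packing
density.

Our argument bypasses the interpolation theorem of \cite{CKMRV22} and does
not reprove it, nor does it exhibit the optimal auxiliary functions. Those
results have uses of their own.

\begin{problem}
Can Proposition~\ref{prop:minimum} be used to give a short construction of
the optimal auxiliary functions, or of the interpolation basis, in $\R^8$ and
$\R^{24}$?
\end{problem}

A proof of universal optimality for the triangular lattice in $\R^2$, by
means of sharp auxiliary functions, has recently been announced \cite{OAI}.
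Our method does not apply to it directly. We rely on equality in
\eqref{eq:basic}, which fails for the triangular lattice of density $1$.

\begin{problem}
Is there a minimum principle that accounts for universal optimality in two
dimensions?
\end{problem}

\end{document}
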